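\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\Tor}{Tor}

\title{A proof of the Additive Basis conjecture,\\ with applications to coset covers and non-vanishing linear maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We prove the Additive Basis conjecture of Jaeger, Linial, Payan, and Tarsi for every prime $p$: the union of any $\lceil 3p/2\rceil-1$ linear bases of $\F_p^n$ is an additive basis. The conjecture was open for all $p\geq 5$. For odd $p$ at least $p$ bases are needed, so our bound is within a factor of $3/2$ of the truth. The result extends to prescribed lists of coefficients, and to abelian $p$-groups.

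The same method shows that an irredundant cover of $\F_p^n$ by affine hyperplanes with spanning normal vectors has more than $pn/4$ members. We deduce that if $k$ cosets form an irredundant cover of an abelian group, then the intersection of the corresponding subgroups has index at most $2.52^{k-1}$.

Finally, we prove the Alon-Jaeger-Tarsi conjecture for every prime $p\geq 7$, and its generalization to $k$ matrices for every prime $p\geq 4k$.
\end{abstract}

\section{Introduction}

Szegedy \cite{Sz07} uncovered close ties between three old problems: the Additive Basis conjecture, the problem of covering abelian groups with cosets, and the Alon-Jaeger-Tarsi conjecture. Building on the group ring method of Nagy and Pach \cite{NP21}, Nagy, Pach, and Tomon \cite{NPT} advanced all three. In this paper we settle the first problem, and obtain bounds for the other two that are optimal up to constant factors. All our results come from one exact sequence, which describes the span of products of linear forms.

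\subsection{Additive Basis conjecture}

A multiset $B$ in an abelian group is an \emph{additive basis} if each element of the group is the sum of some submultiset of $B$. Throughout, unions and cardinalities take multiplicities into account. For a prime $p$, let $c(p)$ be the least $c$ such that for every $n$, the union of any $c$ linear bases of $\F_p^n$ is an additive basis. The Additive Basis conjecture of Jaeger, Linial, Payan, and Tarsi \cite{JLPT} asserts that $c(p)$ is finite.

Alon, Linial, and Meshulam \cite{ALM91} showed that $O(p\log n)$ bases suffice. Esperet, de Joannis de Verclos, Le, and Thomass\'e \cite{EJLT} treated vectors with at most two nonzero entries. The main theorem of \cite{NPT} removes the dependence on $n$ at the price of allowing more coefficients: for $p\geq 5$, one can use $p$ bases and a special set of $2\lfloor\log_2 p\rfloor$ coefficients in place of $\{0,1\}$, and for $p\geq 11$, one can use three bases and all nonzero coefficients. Recently, Yu \cite{Yu} proved $c(3)\leq 4$. To our knowledge, the conjecture was open for every $p\geq 5$. We prove it for all primes.

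\begin{theorem}\label{thm:main}
Let $p$ be a prime, and let $n$ be a positive integer.
\begin{itemize}
\item[(i)] The union of any $\lceil 3p/2\rceil-1$ bases of $\F_p^n$ is an additive basis.

\item[(ii)] Let $B_1,\dots,B_k$ be bases of $\F_p^n$, and assign to each $v\in B_i$ a list $L_{i,v}\subset\F_p$ of size $a_i\geq 1$. If $\sum_{i=1}^k(a_i-1)\geq 3p/2-1$, then every vector has the form $\sum_{i}\sum_{v\in B_i}\alpha_{i,v}v$ with $\alpha_{i,v}\in L_{i,v}$.

\item[(iii)] If the exponent $q$ of a finite abelian group $G$ is a power of $p$, then the union of any $\lceil 3q/2\rceil-1$ generating sets of $G$ is an additive basis.
\end{itemize}
\end{theorem}

By (ii), any three coefficients are enough for $p$ bases, and if $p\geq 7$, then two bases are enough for nonzero coefficients. Part (iii) removes the factor $\log\log|G|$ from a bound of Lev, Muzychuk, and Pinchasi \cite{LMP} in the case of $p$-groups. The original motivation of \cite{JLPT} was the study of flows. Their reduction turns (i) into the statement that $(3p-1)$-edge-connected graphs have modulo $p$ orientations for odd $p$, which is close to the bound $3p-3$ that Lov\'asz, Thomassen, Wu, and Zhang \cite{LTWZ} obtained by graph theoretic methods.

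If $p$ is odd, then $c(p)\geq p$ \cite{ALM91}. Indeed, $(0,-1)$ is not a subset sum of the union of $\{(1,1),(1,-1)\}$ and $p-2$ copies of $\{(1,0),(0,1)\}$. Hence
$$p\leq c(p)\leq \frac{3p-1}{2}.$$
A conjecture on permanents from \cite{ALM91} would give $c(p)=p$. We do not prove this exact value.

\subsection{Coset covers}

A cover is \emph{irredundant} if none of its members can be omitted. Suppose that the cosets $H_1x_1,\dots,H_kx_k$ form an irredundant cover of a group $G$. Then $\bigcap_i H_i$ has finite index by a theorem of Neumann \cite{N54}, and Tomkinson \cite{T87} proved the sharp bound $k!$. For abelian $G$, Pyber \cite{P96} asked for an exponential bound for covers by subgroups, and Szegedy \cite{Sz07} conjectured one for covers by cosets. The bound proved in \cite{NPT} is $e^{O(k\log\log k)}$. An exponential bound was later announced by the same authors in the preprint \cite{NPT2}. Our argument is independent of that preprint, and gives a base close to the optimum.

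\begin{theorem}\label{thm:coset}
If $H_1x_1,\dots,H_kx_k$ is an irredundant coset cover of an abelian group $G$, then
$$|G:H_1\cap\dots\cap H_k|\leq 2.52^{k-1}.$$
\end{theorem}

The base cannot be less than $2$, as is shown by the cover of $\F_2^{k-1}$ by $\{0\}$ and the hyperplanes $\{x_i=1\}$. The new ingredient is Theorem \ref{thm:hyperplane}: an irredundant cover of $\F_p^n$ by affine hyperplanes with spanning normal vectors has more than $pn/4$ members. This order of magnitude is optimal, and it improves the bound $\Omega(n\log p/\log\log p)$ of \cite{NPT}.

\subsection{Non-vanishing linear maps}

According to the Alon-Jaeger-Tarsi conjecture, if $\F$ is a field with at least four elements and $M\in\F^{n\times n}$ is invertible, then for some $x\in\F^n$ all coordinates of $x$ and of $Mx$ are nonzero. Alon and Tarsi \cite{AT89} proved this for fields whose order is not a prime, and Nagy and Pach \cite{NP21} for primes $p>61$, $p\neq 79$. Following DeVos \cite{D00}, call $M\in\F_p^{n\times n}$ \emph{$(a,b)$-choosable} if whenever $X_1,\dots,X_n\subset\F_p$ have size $a$ and $Y_1,\dots,Y_n\subset\F_p$ have size $b$, some $x\in\prod_i X_i$ satisfies $Mx\in\prod_i Y_i$. DeVos conjectured that invertible matrices are $(k+2,p-k)$-choosable. In another direction, it is shown in \cite{NPT} that any $k$ invertible matrices have a common nowhere-zero point if $p>k^{10k}$.

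\begin{theorem}\label{thm:AT}
Let $p$ be a prime, and let $n$ be a positive integer.
\begin{itemize}
\item[(i)] Every invertible $M\in\F_p^{n\times n}$ is $(a,b)$-choosable if $a+b\geq 3p/2+1$. In particular, the Alon-Jaeger-Tarsi conjecture holds for all primes $p\geq 7$.

\item[(ii)] If $p\geq 4k$ and $M_1,\dots,M_k\in\F_p^{n\times n}$ are invertible, then there is an $x\in\F_p^n$ for which all coordinates of $M_1x,\dots,M_kx$ are nonzero.
\end{itemize}
\end{theorem}

Thus $\F_5$ is the only field for which the Alon-Jaeger-Tarsi conjecture remains open, and our method does not reach it. Part (ii) is optimal up to a factor of $2$: if $p\leq 2k-1$, then the rows of $k$ invertible $2\times 2$ matrices can point in all $p+1$ directions.

In Section \ref{sect:products}, we prove two lemmas on products of linear forms. We apply them to additive bases in Section \ref{sect:additive}, to coset covers in Section \ref{sect:coset}, and to non-vanishing linear maps in Section \ref{sect:maps}.

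\section{Products of linear forms}\label{sect:products}

Let $E=\F_p^n$ and $R=\F_p[y_1,\dots,y_n]$. We identify $E$ with the space of linear forms in $R$, so any basis of $E$ may serve as the set of variables. A basis is \emph{adapted} to a subspace $W$ if it contains a basis of $W$. If $q$ is a power of $p$, then $v\mapsto v^q$ is linear, so the ideal $(y_1^q,\dots,y_n^q)$ does not depend on the basis.

Our two key lemmas say that certain products of linear forms lie outside this ideal. The first one concerns multisets with many elements outside each subspace.

\begin{lemma}\label{lemma:dense}
Let $q$ be a power of $p$, and let $B\subset E$ be a multiset. Suppose that for every $r\geq1$ and every subspace $W$ of codimension $r$,
$$|B\setminus W|\geq (q-1)r+\left\lfloor\frac{q(r-1)}{2}\right\rfloor.$$
Then there is a submultiset $T\subset B$ of size $(q-1)n$ such that the coefficient of $(y_1\cdots y_n)^{q-1}$ in $\prod_{v\in T}v$ is nonzero.
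\end{lemma}

For $q=p$, this coefficient is a nonzero multiple of a permanent considered in \cite{ALM91}. Hypotheses of this form appear in the work of Yu \cite{Yu} for $q=3$, and of Peng \cite{Pe87} for $n=2$. The second lemma concerns multisets with few elements inside each subspace.

\begin{lemma}\label{lemma:sparse}
Let $v_1,\dots,v_N\in E$ be nonzero, and let $m_1,\dots,m_N$ be nonnegative integers. Suppose that for every $r\geq 1$ and every subspace $W$ of dimension $r$,
$$\sum_{j:\,v_j\in W}(m_j+1)\leq p\left(\left\lfloor\frac r2\right\rfloor+1\right).$$
Then $\prod_j v_j^{m_j}\notin(y_1^p,\dots,y_n^p)$.
\end{lemma}

Both proofs have the same outline. We resolve a space of products by a complex whose terms are indexed by chains of subspaces. Each term has a basis of monomials, and a count of degrees shows that it cannot obstruct the product that we want.

\subsection{An exact sequence}

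\begin{definition}
A \emph{chain} is a possibly empty set $\sigma=\{W_1\subsetneq\dots\subsetneq W_s\}$ of subspaces of $E$, where $0$ and $E$ are allowed. Let $X$ be a vector space, with a subspace $X_W$ given for every subspace $W$ of $E$. Put $X_\sigma=\sum_{W\in\sigma}X_W$. The \emph{complex of the family} $(X_W)$ is $I^0\to I^1\to\cdots$, where
$$I^s=\bigoplus_{|\sigma|=s}X/X_\sigma,\qquad (\delta x)_\sigma=\sum_{j=1}^{|\sigma|}(-1)^{j-1}x_{\sigma\setminus\{W_j\}}\bmod X_\sigma.$$
\end{definition}

This complex is finite, $I^0=X$, and its cohomology in degree zero is $H^0=\bigcap_W X_W$.

Let $\Omega=\Omega(E)=R\otimes\Lambda(dy_1,\dots,dy_n)$ be the algebra of polynomial differential forms. Its \emph{monomials} are the nonzero products of the $y_i$ and the $dy_i$, taken up to sign. The \emph{degree} of a monomial is the number of its factors, and its \emph{form degree} is the number of its factors $dy_i$. In a basis adapted to $W$, the \emph{$W$-degree} of a monomial is the number of its factors $y_i$ and $dy_i$ with $y_i\in W$. Let $\fa_W$ be the ideal generated by all $v$ and $dv$ with $v\in W$, and put $\fa_W^m=\Omega$ for $m\leq 0$. Then $\fa_W^m$ is spanned by the monomials of $W$-degree at least $m$.

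For a multiset $B\subset E$ and an integer $e$, let $I(B,e)$ be the complex of the family
$$X=\Omega,\qquad X_W=\fa_W^{|B\cap W|-e}.$$
Also, let $J(B,e)$ be the ideal of $\Omega$ generated by the products $\prod_{v\in T}v^*$, where $T\subset B$, $|B\setminus T|\leq e$, and each $v^*$ is either $v$ or $dv$. Thus $J(B,e)=0$ if $e<0$, and $J(B,e)=\Omega$ if $e\geq|B|$.

\begin{lemma}\label{lemma:exact}
The complex $I(B,e)$ has $H^0=J(B,e)$, and $H^s=0$ for all $s\geq 1$.
\end{lemma}

For polynomials, the description of $H^0$ is known from the theory of power ideals and zonotopal algebras \cite{AP10,B10,HR11}, and from the primary decompositions in \cite{BTX,CH03}. Analogous spaces of forms are studied in \cite{RTW}. Our proof follows the deletion-contraction scheme that is standard in this area. It relies on the following cancellation.

\begin{claim}\label{claim:cancel}
Let $0\neq v\in E$, and suppose that $X_{W+\langle v\rangle}\subset X_W$ for every $W$. Then the cohomology of the complex of $(X_W)$ does not change if we keep only the chains whose members all contain $v$.
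\end{claim}

\begin{proof}
The other chains form a subcomplex, and we show that it is exact. For such a chain $\sigma$, let $W(\sigma)$ be its largest member not containing $v$. Adding a member to $\sigma$ either preserves $W(\sigma)$ or increases its dimension. So, filtering by this dimension, it suffices to consider the complex formed by the chains with $W(\sigma)=W$ for a fixed $W$.

In such a chain, all members above $W$ contain $W^+=W+\langle v\rangle$. Hence adding $W^+$ is a bijection from the chains without $W^+$ to the chains with $W^+$. It does not change $X_\sigma$, since $X_{W^+}\subset X_W$. The complex is therefore the mapping cone of an isomorphism, and so it is exact.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:exact}]
A generator of $J(B,e)$ has at least $|B\cap W|-e$ factors coming from $W$, so $J(B,e)\subset H^0$. For the rest, we use induction on $|B|$, for all $E$ and $e$ at once.

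Suppose first that $B$ has no nonzero element. If $e\geq|B|$, then every $X_W$ is $\Omega$, so $I^s=0$ for $s\geq1$, and $H^0=\Omega$. If $e<|B|$, then $X_0=0$. Adding the zero subspace to a chain does not change $X_\sigma$, so the whole complex is the mapping cone of an isomorphism, and all its cohomology vanishes. In both cases the lemma holds.

Now let $0\neq v\in B$, and remove one copy of $v$ from $B$ to get $B'$. We use a bar for images in $E/\langle v\rangle$, and write $\bar\Omega=\Omega(E/\langle v\rangle)$. Consider the filtration
\begin{equation}\label{eq:filtration}
0\subset v\Omega\subset v\Omega+dv\,\Omega\subset\Omega.
\end{equation}
Its successive quotients are identified with $\Omega$, $\bar\Omega$ and $\bar\Omega$, the first by multiplication by $v$ and the second by multiplication by $dv$. For every chain $\sigma$, there is a basis that contains $v$ and is adapted to all members of $\sigma$. In this basis, the terms of (\ref{eq:filtration}) and the spaces $X_W$ with $W\in\sigma$ are all spanned by monomials. Comparing monomials, we see that (\ref{eq:filtration}) induces a filtration of $I(B,e)$ whose three quotients are the complexes of the families
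$$\fa_W^{|B'\cap W|-e}\subset\Omega,\qquad \fa_{\bar W}^{|B'\cap W|-e}\subset\bar\Omega,\qquad \fa_{\bar W}^{|B\cap W|-e}\subset\bar\Omega.$$
Here $W$ still runs over all subspaces of $E$.

The first of these complexes is $I(B',e)$. Claim \ref{claim:cancel} applies to the other two, because replacing $W$ by $W+\langle v\rangle$ preserves $\bar W$ and does not decrease the exponent. If $v\in W$, then $|B'\cap W|=|\bar B'\cap\bar W|$ and $|B\cap W|=|\bar B'\cap\bar W|+1$. So these two complexes have the same cohomology as $I(\bar B',e)$ and $I(\bar B',e-1)$, respectively.

By induction, none of the three complexes has cohomology in positive degree, so neither has $I(B,e)$. Moreover, the quotients of the filtration induced on $H^0$ are $J(B',e)$, $J(\bar B',e)$ and $J(\bar B',e-1)$. Their generators lift to elements of $J(B,e)$: take the same product of elements of $B'$, multiplied by $v$, by $dv$ and by $1$, respectively. Hence $H^0=J(B,e)$.
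\end{proof}

We use exactness through the following standard observation.

\begin{lemma}\label{lemma:shift}
Let $0\to J\to I^0\to I^1\to\cdots$ be a finite exact sequence in an abelian category, and let $h_0,h_1,\dots$ be functors that turn short exact sequences into long exact homology sequences. If $h_{s-1}(I^s)=0$ for all $s\geq1$, then $h_0(I^0/J)=0$.
\end{lemma}

\begin{proof}
Let $Z^s$ be the kernel of $I^s\to I^{s+1}$, so that $Z^1\cong I^0/J$, and $Z^s=0$ for large $s$. The short exact sequence $0\to Z^s\to I^s\to Z^{s+1}\to0$ gives an exact sequence $h_s(Z^{s+1})\to h_{s-1}(Z^s)\to h_{s-1}(I^s)$. Thus $h_{s-1}(Z^s)=0$ for all $s\geq 1$, by downward induction.
\end{proof}

\subsection{Proofs of the key lemmas}

\begin{proof}[Proof of Lemma \ref{lemma:dense}]
For a subspace $W$, choose an adapted basis, and let $P_W\subset R$ be spanned by the monomials whose degree in the variables outside $W$ is at most $|B\setminus W|$. A monomial of degree $D$ lies in $P_W$ exactly if its $W$-degree is at least $|B\cap W|-(|B|-D)$. So $P_W$ does not depend on the basis. Moreover, the degree $D$ part of the complex of the family $(P_W)$ is the direct summand of $I(B,|B|-D)$ of degree $D$ and form degree $0$. Lemma \ref{lemma:exact} therefore gives an exact sequence
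\begin{equation}\label{eq:res}
0\to P\to R\to I^1\to I^2\to\cdots,\qquad I^s=\bigoplus_{|\sigma|=s}R/P_\sigma,
\end{equation}
where $P$ is the span of the products $\prod_{v\in T}v$ with $T\subset B$.

Define the Hasse derivatives $\partial^{(\alpha)}$ by $f(y+z)=\sum_\alpha(\partial^{(\alpha)}f)(y)z^\alpha$, and let $\D$ be the span of those with $\alpha\in\{0,\dots,q-1\}^n$. Equivalently, an element of $\D$ applies to $f(y+z)$ a linear functional in $z$ that vanishes on $(z_1^q,\dots,z_n^q)$. Hence $\D$ does not depend on the basis. We give $\partial^{(\alpha)}$ degree $-|\alpha|$. Lucas's theorem on binomial coefficients implies the following facts.
\begin{itemize}
\item[(a)] $\D$ is the tensor product of the algebras $\F_p[t]/(t^p)$, where $t$ runs over the derivatives $\partial_i^{(p^j)}$ in a single variable with $p^j<q$.
\item[(b)] In the case of one variable, $\F_p[y]$ is a free $\D$-module with basis $y^{q-1},y^{2q-1},\dots$.
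\item[(c)] If $0\neq\alpha\in\{0,\dots,q-1\}^n$, then $(y_1\cdots y_n)^{q-1}$ has coefficient zero in $\partial^{(\alpha)}f$ for every $f$.
\end{itemize}
Each $P_W$ is stable under $\D$, so (\ref{eq:res}) is a sequence of graded $\D$-modules. For a graded $\D$-module $X$, let $h_i(X)$ be the part of $\Tor_i^{\D}(\F_p,X)$ of degree $(q-1)n$. We show that $h_{s-1}(R/P_\sigma)=0$ for every chain $\sigma$ with $s\geq1$ members.

As $P_E=R$, we may assume $E\notin\sigma$. Let $W$ be the smallest member of $\sigma$, and let $r$ be its codimension, so that $s\leq r$. Choose a basis adapted to all members of $\sigma$, with $W=\langle y_{r+1},\dots,y_n\rangle$. Then
$$R/P_\sigma=M\otimes\F_p[y_{r+1},\dots,y_n],$$
where $M$ is a quotient of $\F_p[y_1,\dots,y_r]$ that lives in degrees at least $|B\setminus W|+1$. Write $\D=\D'\otimes\D''$ correspondingly. By (b), the second factor is a free $\D''$-module whose generators have degree at least $(q-1)(n-r)$. Thus $\Tor_i^{\D}(\F_p,R/P_\sigma)$ is a direct sum of copies of $\Tor_i^{\D'}(\F_p,M)$, each shifted up in degree by at least $(q-1)(n-r)$.

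Over $\F_p[t]/(t^p)$, the module $\F_p$ has a free resolution whose maps are alternately multiplication by $t$ and by $t^{p-1}$. Since $\deg t\geq-q/p\geq-q/2$, the generator of its $i$-th term has degree at least $-qi/2$. By (a), the tensor product of these resolutions is a free resolution of $\F_p$ over $\D'$, and it satisfies the same bound. It follows that $\Tor_{s-1}^{\D}(\F_p,R/P_\sigma)$ lives in degrees at least
$$|B\setminus W|+1-\frac{q(r-1)}{2}+(q-1)(n-r)>(q-1)n,$$
where we used the hypothesis. So $h_{s-1}(R/P_\sigma)=0$, as claimed.

Lemma \ref{lemma:shift} now gives $h_0(R/P)=0$. This means that $(y_1\cdots y_n)^{q-1}$ is an element of $P$ plus a sum of terms $\partial^{(\alpha)}f$ with $\alpha$ as in (c). By (c), this monomial has a nonzero coefficient in some element of $P$, and hence in one of the products spanning $P$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:sparse}]
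Let $B$ consist of $m_j+1$ copies of $v_j$ for each $j$. We use the complex $I(B,0)$, so $X_W=\fa_W^{|B\cap W|}$, and we put $J=J(B,0)$. As $dv_j\,dv_j=0$, every element of $J$ is divisible by $\prod_jv_j^{m_j}$. It is therefore enough to find an element of $J$ in which
$$\omega=(y_1\cdots y_n)^{p-1}dy_1\cdots dy_n$$
has a nonzero coefficient.

The exterior derivative $d$ preserves degrees and the ideals $X_W$, and it commutes with multiplication by the $y_i^p$. So we may work with graded complexes $X$ of modules over $\F_p[y_1^p,\dots,y_n^p]$, with form degrees between $0$ and $n$. For such an $X$, consider the Koszul complex
$$K(X)=X\otimes\Lambda(\epsilon_1,\dots,\epsilon_n)\qquad\text{with differential}\qquad d+\sum_i y_i^p\,\frac{\partial}{\partial\epsilon_i},$$
where the $\epsilon_i$ are odd variables of degree $p$. An element of form degree $a$ with $b$ factors $\epsilon_i$ is placed in homological degree $n-a+b$. Since $v\mapsto v^p$ is linear, $K(X)$ does not depend on the basis. The functor $K$ is exact. Let $h_i(X)$ be the part of the $i$-th homology of $K(X)$ of degree $pn$. We show that $h_{s-1}(\Omega/X_\sigma)=0$ for every chain $\sigma$ with $s\geq1$ members.

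As $X_0=\Omega$, we may assume $0\notin\sigma$. Let $W$ be the largest member of $\sigma$, and let $r=\dim W$, so that $s\leq r$. Choose a basis adapted to all members of $\sigma$, with $W=\langle y_1,\dots,y_r\rangle$. Then $\Omega/X_\sigma=M\otimes\Omega''$, where $\Omega''$ consists of the forms in $y_{r+1},\dots,y_n$, and $M$ is a quotient of $\Omega(W)$ that lives in degrees less than $|B\cap W|$. Correspondingly,
$$K(\Omega/X_\sigma)=K'(M)\otimes K''(\Omega''),$$
where $K'$ and $K''$ are the same construction in the first $r$ and in the last $n-r$ variables. The elements $y_{r+1}^p,\dots,y_n^p$ form a regular sequence on $\Omega''$, and the quotient lives in degrees at most $p(n-r)$. So the same holds for the homology of $K''(\Omega'')$. By the K\"unneth formula, it remains to show that all homology of $K'(M)$ of degree at least $pr$ has homological degree at least $r$.

We first compute the cohomology of $(M,d)$, as in Cartier's description of de Rham cohomology. Grade $\Omega(W)$ by $\Z^r$, giving both $y_i$ and $dy_i$ the $i$-th unit vector as multidegree. Whether a monomial lies in $X_\sigma$ depends only on its multidegree, so $(M,d)$ is a direct sum of some of the multigraded components of $(\Omega(W),d)$. The component of multidegree $\alpha$ is the tensor product, over the $i$ with $\alpha_i>0$, of the two-term complexes $y_i^{\alpha_i}\mapsto\alpha_iy_i^{\alpha_i-1}dy_i$. It is exact unless $p$ divides every $\alpha_i$. So the cohomology of $(M,d)$ is spanned by classes that have degree $pm$ and form degree $a\leq m$ for some integer $m$. Here $pm<|B\cap W|$, and the hypothesis gives $m\leq r/2$.

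Filtering $K'(M)$ by the number of factors $\epsilon_i$ shows that the dimension of its homology, in each degree and homological degree, is at most that of $H(M,d)\otimes\Lambda(\epsilon_1,\dots,\epsilon_r)$. A class as above, multiplied by $b$ factors $\epsilon_i$, has degree $p(m+b)$. If this is at least $pr$, then its homological degree is
$$r-a+b\geq 2(r-m)\geq r.$$
This proves that $h_{s-1}(\Omega/X_\sigma)=0$.

By Lemmas \ref{lemma:exact} and \ref{lemma:shift}, we have $h_0(\Omega/J)=0$. Thus $\omega$ is the sum of an element of $J$, an exact form, and a form with coefficients in $(y_1^p,\dots,y_n^p)$. The coefficient of $\omega$ is zero in the last two summands, so it is nonzero in the first.
\end{proof}

\begin{corollary}\label{cor:avoid}
Under the hypothesis of Lemma \ref{lemma:sparse}, let $Z_j\subset\F_p$ have size $m_j$ for each $j$. Then some $x\in\F_p^n$ satisfies $\langle v_j,x\rangle\notin Z_j$ for all $j$.
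\end{corollary}

\begin{proof}
By Lemma \ref{lemma:sparse}, the polynomial $\prod_j\prod_{z\in Z_j}(v_j-z)$ has a monomial of top degree in which all exponents are less than $p$. By the Combinatorial Nullstellensatz \cite{A99}, it does not vanish on all of $\F_p^n$.
\end{proof}

\section{Additive bases}\label{sect:additive}

We derive the first two parts of Theorem \ref{thm:main} from a statement about arbitrary sequences of vectors.

\begin{theorem}\label{thm:lists}
Let $v_1,\dots,v_N\in\F_p^n$, and let $L_1,\dots,L_N\subset\F_p$ be nonempty. Suppose that for every $r\geq 1$ and every subspace $W$ of codimension $r$,
$$\sum_{j:\,v_j\notin W}(|L_j|-1)\geq(p-1)r+\left\lfloor\frac{p(r-1)}{2}\right\rfloor.$$
Then every vector of $\F_p^n$ has the form $\sum_j\alpha_jv_j$ with $\alpha_j\in L_j$.
\end{theorem}

To pass from products to sums, we use the group ring $\F_p[\Z_q^n]$, as in the work of Olson \cite{O69} and Peng \cite{Pe87}. Write its elements as $\sum_wc_wg^w$, and let $e_1,\dots,e_n$ be the standard generators of $\Z_q^n$. Setting $y_i=g^{e_i}-1$ identifies this ring with $R/(y_1^q,\dots,y_n^q)$. Then $g^v-1$ is the linear form $v\bmod p$ plus terms of higher degree. All monomials of degree greater than $(q-1)n$ vanish, and the only nonzero monomial of degree $(q-1)n$ is $(y_1\cdots y_n)^{q-1}=\sum_wg^w$. Therefore, if the reduction modulo $p$ of a multiset $T\subset\Z_q^n$ satisfies the conclusion of Lemma \ref{lemma:dense}, then
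\begin{equation}\label{eq:all}
\prod_{v\in T}(g^v-1)=c\sum_{w\in\Z_q^n}g^w\qquad\text{for some }c\neq0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lists}]
Apply Lemma \ref{lemma:dense} with $q=p$ to the multiset with $|L_j|-1$ copies of each $v_j$. Suppose that the resulting $T$ uses $m_j$ of the copies of $v_j$. For $\alpha\in\{0,\dots,p-1\}$, we have $g^{\alpha v_j}=\sum_i\binom{\alpha}{i}(g^{v_j}-1)^i$. As $m_j<|L_j|\leq p$, the functions $\binom{\alpha}{0},\dots,\binom{\alpha}{m_j}$ of $\alpha$ are linearly independent on $L_j$. So some linear combination $f_j$ of the elements $g^{\alpha v_j}$ with $\alpha\in L_j$ is congruent to $(g^{v_j}-1)^{m_j}$ modulo $(g^{v_j}-1)^{m_j+1}$.

Since $\sum_jm_j=(p-1)n$, the higher powers contribute nothing to $\prod_jf_j$, and this product equals the left side of (\ref{eq:all}). Hence every $g^w$ appears in it. But only sums $w=\sum_j\alpha_jv_j$ with $\alpha_j\in L_j$ can appear.
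\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A spanning set has at least $r$ elements outside any subspace of codimension $r$, and $(3q/2-1)r\geq(q-1)r+q(r-1)/2$. With $q=p$, this shows that (ii) follows from Theorem \ref{thm:lists}. Part (i) is the case of (ii) in which all lists are $\{0,1\}$.

For (iii), let $n$ now denote the rank of $G$, and choose a surjection $\Z_q^n\to G$ that induces an isomorphism $\F_p^n\to G/pG$. Lift all elements of the given generating sets to $\Z_q^n$. Each lifted set spans $\F_p^n$ modulo $p$, so Lemma \ref{lemma:dense} applies to the reduction of their union. By (\ref{eq:all}), every element of $\Z_q^n$ is a subset sum of the lifts. Projecting to $G$ completes the proof.
\end{proof}

\section{Coset covers}\label{sect:coset}

For a prime $p$, put
$$\mu_p=\max\left\{\frac{3p-2}{p+2},\ \frac p4\right\}.$$
The first term is the larger one exactly when $p\leq 7$. Theorem \ref{thm:coset} rests on the following bound.

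\begin{theorem}\label{thm:hyperplane}
Every irredundant cover of $\F_p^n$ by affine hyperplanes whose normal vectors span $\F_p^n$ has at least $\mu_pn+1$ members.
\end{theorem}

The hyperplanes $\{x_i=a\}$ with $a\neq0$, together with $\{x_1+\dots+x_n=0\}$, form such a cover with $(p-1)n+1$ members. So the theorem is sharp up to a factor of $4$. We first show that every cover, irredundant or not, has a dense part.

\begin{lemma}\label{lemma:densepart}
Let $\ell_1,\dots,\ell_N$ be linear forms on a finite vector space $V$ over $\F_p$, and suppose that the sets $\{\ell_j=z_j\}$ cover $V$. For $T\subset[N]$, let $\rho(T)$ be the rank of $\{\ell_j:j\in T\}$. Then $|T|\geq\mu_p\rho(T)+1$ for some $T\subset[N]$.
\end{lemma}

\begin{proof}
If some $\ell_j$ is zero, take $T=\{j\}$. So assume that all $\ell_j$ are nonzero.

Let $p\geq11$. The conclusion of Corollary \ref{cor:avoid} fails for the forms $\ell_j$ and the sets $Z_j=\{z_j\}$. Hence there is a subspace $W$ of dimension $r\geq1$ such that $T=\{j:\ell_j\in W\}$ satisfies $2|T|>p(\lfloor r/2\rfloor+1)\geq p(r+1)/2$. As $\rho(T)\leq r$, we get $|T|>p\rho(T)/4+1$.

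Now let $p\leq7$. Let $C\subset\F_p^N$ be the image of the map $x\mapsto(\ell_1(x),\dots,\ell_N(x))$, and let $v_j$ be the image of the $j$-th unit vector in $\F_p^N/C$. The covering property says that $\sum_j\alpha_jv_j\neq0$ whenever $\alpha_j\neq z_j$ for all $j$. Apply Theorem \ref{thm:lists} with $L_j=\F_p\setminus\{z_j\}$. We find a subspace $W$ of $\F_p^N/C$ of codimension $r\geq1$ such that $T=\{j:v_j\notin W\}$ satisfies
$$(p-2)|T|+1\leq(p-1)r+\frac{p(r-1)}{2}.$$
The annihilator of $W$ is an $r$-dimensional space of linear relations among the $\ell_j$ with $j\in T$, so $r\leq|T|-\rho(T)$. Substituting this and rearranging gives $(p+2)(|T|-1)\geq(3p-2)\rho(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyperplane}]
Let the hyperplanes be $\{\ell_j=z_j\}$ for $j\in[N]$, and choose $T\subset[N]$ to maximize $|T|-\mu_p\rho(T)$. By Lemma \ref{lemma:densepart}, the maximum is at least $1$, so it suffices to show that $T=[N]$.

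Otherwise, by irredundancy, some point $x$ lies on none of the hyperplanes indexed by $T$. Let $V=\bigcap_{j\in T}\ker\ell_j$. Then $x+V$ is covered by the hyperplanes indexed by $[N]\setminus T$. For $T'\subset[N]\setminus T$, the restrictions to $V$ of the forms indexed by $T'$ have rank $\rho(T\cup T')-\rho(T)$. So Lemma \ref{lemma:densepart} provides such a $T'$ with $|T'|>\mu_p(\rho(T\cup T')-\rho(T))$. This contradicts the choice of $T$.
\end{proof}

The passage from hyperplanes to arbitrary cosets is due to Nagy, Pach, and Tomon, following an argument of Szegedy \cite{Sz07}. Let $\phi(p,n)$ be the least size of a cover as in Theorem \ref{thm:hyperplane}, and let $\lambda_p=\inf_{n\geq1}(\phi(p,n)-1)/n$.

\begin{lemma}[{\cite[Lemma 4.6]{NPT}}]\label{lemma:reduction}
Let $G$ be an abelian group whose order has prime factorization $p_1^{n_1}\cdots p_m^{n_m}$. If $H_1x_1,\dots,H_kx_k$ is an irredundant coset cover of $G$ and $\bigcap_iH_i$ is trivial, then $k\geq1+\sum_in_i\lambda_{p_i}$.
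\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:coset}]
By Neumann's theorem, after factoring out $\bigcap_iH_i$ we may assume that $G$ is finite and that this intersection is trivial. Theorem \ref{thm:hyperplane} states that $\lambda_p\geq\mu_p$. For $p=2,3,5,7$, the number $p^{1/\mu_p}$ equals $2$, $3^{5/7}$, $5^{7/13}$ and $7^{9/19}$, respectively, and for $p\geq11$ it is at most $11^{4/11}$. The largest of these is $7^{9/19}<2.52$. Hence, by Lemma \ref{lemma:reduction},
\[
|G|=\prod_ip_i^{n_i}\leq2.52^{\sum_in_i\mu_{p_i}}\leq2.52^{k-1}.\qedhere
\]
\end{proof}

\section{Non-vanishing linear maps}\label{sect:maps}

For several matrices, we can also forbid more than one value in each coordinate.

\begin{theorem}\label{thm:strongAT}
Let $k,t$ be positive integers, let $p\geq2k(t+1)$ be a prime, and let $M_1,\dots,M_k\in\F_p^{n\times n}$ be invertible. For $i\in[k]$ and $j\in[n]$, let $Z_{i,j}\subset\F_p$ have size $t$. Then there is an $x\in\F_p^n$ with $(M_ix)_j\notin Z_{i,j}$ for all $i$ and $j$.
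\end{theorem}

\begin{proof}
A subspace of dimension $r$ contains at most $r$ rows of each $M_i$, and $kr(t+1)\leq pr/2$. So Corollary \ref{cor:avoid} applies to the $kn$ rows, with all multiplicities $m_j$ equal to $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AT}]
Part (ii) is Theorem \ref{thm:strongAT} with $Z_{i,j}=\{0\}$. For (i), apply Theorem \ref{thm:main}(ii) to the two bases $\{Me_i\}$ and $\{-e_i\}$, with lists $X_i$ and $Y_i$, respectively. This is possible because $(a-1)+(b-1)\geq3p/2-1$. A representation of the zero vector gives $x\in\prod_iX_i$ with $Mx\in\prod_iY_i$. Finally, $a=b=p-1$ satisfies $a+b\geq3p/2+1$ for all $p\geq7$, so for these primes we may take every list to be $\F_p\setminus\{0\}$.
\end{proof}

\end{document}
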